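\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,mathpazo}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cF}{\mathcal F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title[The stochastic zeta conjecture over a fixed function field]{The stochastic zeta conjecture for automorphic $L$-functions over a fixed function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the GUE conjecture and the stochastic zeta conjecture, with no restriction on the Fourier support of test functions, for harmonically weighted families of cuspidal $L$-functions on $\GL_n$ over $\Fq(T)$. The finite field is fixed and arbitrary. The conductor tends to infinity, and the rank $n$ tends to infinity as slowly as one wishes. In particular, every such field carries a sequence of primitive $L$-functions whose rescalings at a random height converge to the stochastic zeta function. The proof combines an exact orthogonality relation for certain Dirichlet polynomials, whose length can be any given power of the conductor, with a characterization of the sine process by relations of this type.
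\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The GUE conjecture of Montgomery \cite{M73} and Rudnick and Sarnak \cite{RS96} predicts that the zeros of an $L$-function, seen from a random height and rescaled to unit density, converge to the sine process $X$. Chhaibi, Najnudel and Nikeghbali \cite{CNN17} attached to this process the \emph{stochastic zeta function}
$$\xi_\infty(z)=e^{i\pi z}\lim_{A\to\infty}\prod_{x\in X,\ |x|\le A}\Big(1-\frac zx\Big),$$
and conjectured that it is the limit in law of
$\zeta(\frac12+i\omega T-\frac{2\pi iz}{\log T})/\zeta(\frac12+i\omega T)$, for $\omega$ uniform on $[0,1]$. Najnudel and Nikeghbali \cite{NN22} found general conditions under which convergence of zeros implies convergence of functions. They proved that the two conjectures are equivalent if the zeros of $\zeta$ are simple and on the critical line (see also Sodin \cite{S18}). One consequence of the conjectures, the Cauchy law of the logarithmic derivative, is now known for various zeta functions over finite fields \cite{NN26}. It does not distinguish the sine process from other stationary processes.

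The difficulty therefore lies with the zeros. Over a fixed global field, their correlations have been computed for test functions whose Fourier transform is supported in a bounded range: see \cite{M73,RS96} for a single $L$-function and \cite{CLLR14,R10} for families. The correlations obtained in \cite{RS96} do not determine the limit \cite{LR20}. The full law was proved by Katz and Sarnak \cite{KS99} over function fields, by letting the size $q$ of the constant field tend to infinity first; see also \cite{K13}. Homological stability \cite{BDPW,MPPR} has since given results for quadratic $L$-functions in a range which grows with $q$ \cite{W24}. For a given $q$, that range is again bounded.

In this article we prove both conjectures for natural families over a fixed field $F=\Fq(T)$. The part played by $q$ in the work of Katz and Sarnak is taken by the rank. To our knowledge, these are the first families of primitive $L$-functions over a fixed global field for which the GUE law is established in full.

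\medskip
Let $\A$ be the adele ring of $F$, and let $\psi$ be a nontrivial character of $\A/F$ attached to the differential $dT$. It has conductor $\mathcal O_P$ at each prime $P$ of $\Fq[T]$, and $T^{-2}\mathcal O_\infty$ at infinity. Let $n\ge3$ and $N\geq 1$ be coprime, put $r=N/n$, and fix $c_0\in\Fq^\times$. On row vectors of $F_\infty^n$, with basis $e_1,\dots,e_n$, we use the norm
\begin{equation}\label{norm}
\|x\|_\infty=\max_i|x_i|\,q^{-ir}.
\end{equation}
The matrix $\beta$ given by $e_i\beta=e_{i-1}$ for $i\ge2$ and $e_1\beta=c_0T^Ne_n$ multiplies all norms by $q^r$. Set
$$K_\infty=\{1+x:\ \|x\|_\infty\le q^{-r-1}\},\qquad \theta(1+x)=\psi_\infty(\operatorname{tr}\beta x),$$
where matrices carry the operator norm. Then $\theta$ is a character of $K_\infty$, trivial on $1+x$ when $\|x\|_\infty<q^{-r-1}$. We extend it trivially to $K=K_\infty\prod_P\GL_n(\mathcal O_P)$.

We denote by $\cF=\cF_{n,N}$ the finite set of cuspidal representations $\pi$ of $\GL_n(\A)$ which contain a vector transforming by $\theta$ under $K$, and whose central character is trivial on $T\in F_\infty^\times$. They are unramified at all primes. At infinity they are supercuspidal, with conductor exponent $2n+N$ \cite{B87}. This is the analogue in rank $n$ of the family of Dirichlet characters ramified only at infinity \cite{K13}, which is the usual function field model for the shifts $\zeta(\frac12+it)$. We give $\cF$ the harmonic weights of the Kuznetsov formula:
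$$w(\pi)\ \propto\ \sum_\varphi\Big|\int_{U(F)\backslash U(\A)}\varphi(u)\overline{\psi(u)}\,du\Big|^2,\qquad \sum_{\pi\in\cF}w(\pi)=1.$$
Here $U$ is the upper unipotent group, $\psi(u)=\psi(\sum_i u_{i,i+1})$, and $\varphi$ runs over an orthonormal basis of the $\theta$-vectors of $\pi$.

By the Riemann hypothesis, due in this setting to Deligne and L.~Lafforgue \cite{L02},
$$L(s,\pi)=\prod_{j=1}^N\big(1-e^{i\vartheta_j}q^{1/2-s}\big),\qquad \vartheta_j\in\R .$$
For $\omega\in[0,1]$, let $X_{\pi,\omega}$ be the multiset of the points $N(\vartheta_j/2\pi-\omega+k)$, where $1\le j\le N$ and $k\in\mathbb Z$. These are the rescaled zeros seen from the height $2\pi\omega/\log q$. We also put
$$\xi_{\pi,\omega}(z)=\frac{L\big(\frac12+\frac{2\pi i}{\log q}(\omega-\frac zN),\pi\big)}{L\big(\frac12+\frac{2\pi i}{\log q}\,\omega,\pi\big)}.$$
The space of entire functions is endowed with the topology of uniform convergence on compact sets. Our main result is the following.

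\begin{theorem}\label{main}
Fix any prime power $q$. Let $(n,N)$ run through coprime pairs such that $n\to\infty$ and $\log n/\log N\to0$. Choose $\pi\in\cF_{n,N}$ with probability $w(\pi)$, and independently $\omega$ uniform on $[0,1]$.
\begin{enumerate}
\item The process $X_{\pi,\omega}$ converges in law to the sine process, and $\xi_{\pi,\omega}$ converges in law to $\xi_\infty$.
\item Let $d(\pi)$ be the Prokhorov distance between the law of $\xi_{\pi,\omega}$, with $\pi$ fixed, and the law of $\xi_\infty$. Then $d(\pi)\to0$ in probability.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{coro}
Fix $q$.
\begin{enumerate}
\item For every $\delta>0$ and every sufficiently large fixed $n$, we have
$$\limsup_{N\to\infty,\ (N,n)=1}\ \sum_{\pi\in\cF_{n,N}}w(\pi)d(\pi)\le\delta.$$
\item In the setting of Theorem \ref{main}, for every $k$ and every Schwartz function $\phi$ on $\R^k$,
$$\E\sum_{x_1,\dots,x_k}\phi(x_1,\dots,x_k)\longrightarrow\int_{\R^k}\phi(x)\det\Big(\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big)dx,$$
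the sum being over points of $X_{\pi,\omega}$ with distinct labels.
\item There is a sequence of cuspidal representations $\pi_k$ over $\Fq(T)$ such that $\xi_{\pi_k,\omega}$ converges in law to $\xi_\infty$.
\end{enumerate}
\end{corollary}

\begin{remark}
The rank has to grow for the error to vanish. We obtain no exact limit for fixed $n$, and nothing for $n=1$ or for the Riemann zeta function. We have not removed the harmonic weights.
\end{remark}

Two results of independent interest enter the proof. Write $\lambda_\pi(P)$ for the trace of the unitary Satake parameter at $P$, and $p_m(\pi)=\sum_je^{im\vartheta_j}$. The explicit formula and the Ramanujan bound \cite{L02} give
\begin{equation}\label{explicit}
p_m(\pi)=-mq^{-m/2}\sum_{\deg P=m}\lambda_\pi(P)+O(n).
\end{equation}
We consider polynomials in variables $x_P$ indexed by the primes. We call the ordinary degree of such a polynomial its \emph{length}, and we give $x_P$ the \emph{weight} $\deg P$. Let $f(\pi)$ be the value of $f$ at $x_P=\lambda_\pi(P)$, and $f(G)$ its value at independent standard complex Gaussian variables. Put
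$$\langle f,a\rangle_\cF=\sum_\pi w(\pi)f(\pi)\overline{a(\pi)},\qquad \langle f,a\rangle_G=\E\big[f(G)\overline{a(G)}\big].$$
These two forms agree for polynomials of length less than $n$ and of the same weight less than $N-r$ (Corollary \ref{short}). This is the classical, diagonal range. The next theorem goes arbitrarily far beyond it.

\begin{theorem}\label{ortho}
Let $0<\eps<1/2$. There is $n_0=n_0(\eps,q)$ such that, for coprime $N\ge n\ge n_0$, there are linear forms $\tau_m$ in the variables of weight $m$, for $\eps N\le m\le N/\eps$, with the following properties.
\begin{enumerate}
\item We have $\tau_m(\pi)=-p_m(\pi)+O(n)$ on $\cF$, and $\langle\tau_m,\tau_m\rangle_G=m(1+o(1))$ as $N\to\infty$, uniformly.
\item Let $l\le1/\eps$ and $m_1,\dots,m_l\in[\eps N,(1-\eps)N]$. Put $m(C)=\sum_{i\in C}m_i$ and
\begin{equation}\label{defa}
a=\sum_{\sigma\in S_l}\operatorname{sgn}(\sigma)\prod_{C\text{ cycle of }\sigma}\tau_{m(C)}.
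\end{equation}
Then $\langle f,a\rangle_\cF=\langle f,a\rangle_G$ for every $f$ of weight $m_1+\dots+m_l$ and length less than $n$.
\end{enumerate}
\end{theorem}

To see why such a combination is needed, take $l=2$, let $p_m$ be the trace of the $m$-th power of a Haar unitary matrix of size $N$, and suppose $k=m_1+m_2>N$. Then $\E|p_k|^2=N$ and $\E[p_k\overline{p_{m_1}p_{m_2}}]=k-N$. Neither has its Gaussian value, but their sum does.

The second result says that these relations determine the limit. For $I\subset(0,\infty)$, let $\mathcal S_I$ be the space of functions $\eta(x)=\int\hat\eta(\xi)e^{2\pi i\xi x}d\xi$ with $\hat\eta\in C_c^\infty(I)$, and put $\mathcal S=\mathcal S_{(0,\infty)}$. For a point process $X$, write $X(\eta)=\sum_{x\in X}\eta(x)$ when $\eta\in\mathcal S$. Let $Z(\eta)$ be the circular complex Gaussian process, linear in $\eta$, with
$$\E|Z(\eta)|^2=\|\eta\|^2:=\int_0^\infty\xi\,|\hat\eta(\xi)|^2d\xi.$$
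Define $H_l(\gamma;X)$ by the formal identity $\sum_{l\geq 0}H_l(\gamma;X)s^l=\exp\big(\sum_{b\ge1}X(\gamma^b)s^b/b\big)$, and $H_l(\gamma;Z)$ likewise.

\begin{theorem}\label{charac}
Let $X$ be a stationary point process of intensity one on $\R$, possibly with multiple points. Assume that the number of points in $(0,x]$ has moments of all orders, and variance $O(\log(2+x))$. Then $X$ is the sine process if and only if
\begin{equation}\label{BS}
\E\big[\overline{f(X)}\,H_l(\gamma;X)\big]=\E\big[\overline{f(Z)}\,H_l(\gamma;Z)\big]
\end{equation}
for all $l\ge0$, all $\gamma\in\mathcal S_{(0,1)}$, and all polynomials $f(X)$ in finitely many $X(\eta)$, $\eta\in\mathcal S$.
\end{theorem}

Several ideas come from earlier work. We build Poincar\'e series one mirabolic step at a time, in the language of vector bundles, as in \cite{La87,FGV02}. Lemma \ref{vanish} is in the spirit of the vanishing statement of \cite{FGV02}. That large rank gives access to high moments is visible in \cite{J22}, and the Kuznetsov formula in arbitrary rank is used in \cite{Bl23}. The relations \eqref{BS} are a continuous form of the exact evaluation of Toeplitz determinants with Bernstein--Szeg\H{o} weights. Ratios multiplied by a Cauchy determinant are classical observables \cite{BOS06}, and Bourgade and Huang \cite{BH26} use ratios to characterize the sine process by a different hierarchy, the loop equations.

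Section \ref{poincare} reduces orthogonality to a statement about short vectors. Theorems \ref{ortho} and \ref{charac} are proved in Sections \ref{sec-ortho} and \ref{sec-charac}, and Theorem \ref{main} and Corollary \ref{coro} in Section \ref{sec-main}.

\section{Poincar\'e series and short vectors}\label{poincare}

\subsection{Normed spaces}
By a \emph{normed space} we mean a finite-dimensional $F$-space $Q$ with an $\Fq[T]$-lattice $\Lambda$, which defines a norm at each prime, and an ultrametric norm at infinity. Subspaces and quotients inherit this structure. The lattice has a basis $b_1,b_2,\dots$ which is orthogonal at infinity \cite{Le85,Ba16}. The numbers $d_i=-\log_q\|b_i\|_\infty$, in decreasing order, are the \emph{slopes} of $Q$, and their sum is its \emph{degree}. We use the following standard consequences.

The degree is additive in exact sequences, and a line $Fs$ has degree $-\sum_v\log_q\|s\|_v$. The slope $d_i$ is the largest $d$ such that $\Lambda$ contains $i$ independent vectors of norm at most $q^{-d}$. Hence
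\begin{equation}\label{excess}
\ex(Q;D):=\sum_i(d_i-D)_+=\max_{V\subset Q}(\deg V-D\dim V).
\end{equation}
A line not contained in a subspace $V$ has degree at most the largest slope of $Q/V$. If the successive quotients of a complete flag have degrees in an interval, then so do all the slopes.

We embed $\GL_j$ in the upper left corner of $\GL_n$. An element $g\in\GL_j(\A)$ defines a normed space $Q(g)$: it is $F^j$ with the norms $x\mapsto\|xg_v\|_v$, where we take the maximum norm at the primes and \eqref{norm} at infinity. Up to isomorphism, $Q(g)$ depends only on $\GL_j(F)g(K\cap\GL_j(\A))$.

For a finitely supported family $\mu=(\mu(P))_P$ of partitions, let $\varpi^\mu$ be the diagonal matrix with component $\operatorname{diag}(P^{\mu_i(P)})$ at each $P$. If $g\in U(\A)\varpi^\mu K$, the flag $\langle e_j\rangle\subset\langle e_j,e_{j-1}\rangle\subset\cdots$ of $Q(g)$ has successive quotients of degrees
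\begin{equation}\label{flag}
ir+\sum_P\mu_i(P)\deg P,\qquad i=j,j-1,\dots,1.
\end{equation}

\subsection{Whittaker functions}
The characters $\psi$ and $\theta$ agree on $U(\A)\cap K$. So there is a function $W_1$ on $\GL_n(\A)$, supported on $U(\A)K$, with $W_1(uk)=\psi(u)\theta(k)$.

On $\GL_j$, let $t_P$ be $|P|^{-(j-1)/2}$ times the Hecke operator which sums over the sublattices of $\Lambda$ of colength one at $P$. We normalize Satake parameters so that $t_P$ acts by their trace. The opposite convention replaces $\pi$ by its contragredient, which only reflects the zeros. A polynomial $f$ acts as $f((t_P)_P)$, and we put $W_f=fW_1$.

Regard $x_P$ as the trace of a matrix $g_P$, and expand $f=\sum_\mu f_\mu\prod_Ps_{\mu(P)}(g_P)$ in Schur functions. By Shintani's formula \cite{Sh76}, in the dual form used in \cite{FGKV98}, $W_f$ is supported on the union of the sets $U(\A)\varpi^\mu K$, and
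\begin{equation}\label{shintani}
W_f(\varpi^\mu)=f_\mu\,\delta^{1/2}(\varpi^\mu),
\end{equation}
where $\delta$ is the modular character of the Borel subgroup. The number of rows of each $\mu(P)$ which occurs is at most the length of $f$. If $f$ has weight $k$, then $\sum_P|\mu(P)|\deg P=k$. For lengths less than $n$, the identity $\sum_{|\mu|=b}(\dim\mu)^2=b!$ gives
\begin{equation}\label{gauss}
\langle W_f,W_a\rangle_{L^2(U(\A)\backslash\GL_n(\A))}=\|W_1\|^2\sum_\mu f_\mu\overline{a_\mu}=\|W_1\|^2\langle f,a\rangle_G.
\end{equation}

Let $M_j\subset\GL_j$ be the stabilizer of $e_j$, and $U_j=U\cap\GL_j$. Let $U^j\subset U$ consist of the matrices whose upper left $j\times j$ block is the identity. Define
$$\Phi_f^{(j)}(g)=\sum_{\gamma\in U_j(F)\backslash M_j(F)}W_f(\gamma g),\qquad \mathcal P_f(g)=\sum_{\gamma\in U(F)\backslash\GL_n(F)}W_f(\gamma g).$$
Then
\begin{equation}\label{rec}
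\Phi_f^{(j+1)}(g)=\sum_{\gamma\in M_j(F)\backslash\GL_j(F)}\Phi_f^{(j)}(\gamma g).
\end{equation}
If $j$ is at least the length of $f$, then $\Phi_f^{(j)}$ is supported on $U^j(\A)\GL_j(\A)K$. Its modulus is left invariant under $U^j(\A)$ and right invariant under $K$.

\begin{lemma}\label{cusp}
Every function on $\GL_n(F)\backslash\GL_n(\A)$ which transforms by $\theta$ under $K$ is cuspidal.
\end{lemma}
\begin{proof}
It suffices to show that $\theta$ is nontrivial on $K_\infty\cap(1+\operatorname{Hom}(F_\infty^n/V,V))$ for each proper nonzero subspace $V$. Suppose not, and use an orthogonal basis adapted to $V$. The block of $\beta$ which maps $V$ to its complement then has norm less than $q^r$. Removing this block gives a matrix which preserves $V$ and still multiplies all norms by $q^r$. Its determinant on $V$ has absolute value $q^{r\dim V}$. This is impossible, since $r\dim V$ is not an integer.
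\end{proof}

\begin{lemma}\label{criterion}
Let $f$ and $a$ have the same weight, and lengths less than $n$. Suppose that, whenever $\Phi_a^{(n)}(g)\ne0$, the line $Fe_n$ is the only line of $Q(g)$ of degree at least $N$. Then $\langle f,a\rangle_\cF=\langle f,a\rangle_G$.
\end{lemma}
\begin{proof}
The terms of \eqref{rec} transform by distinct characters under the unipotent radical of $M_{j+1}$. Parseval's identity and unfolding show that the inner product of $\Phi^{(j)}_f$ and $\Phi^{(j)}_a$ on $M_j(F)U^j(F)\backslash\GL_n(\A)$ does not depend on $j$. For $j=1$ it is given by \eqref{gauss}.

If $\Phi^{(n)}_f(g)\neq0$ or $\Phi^{(n)}_a(g)\neq0$, then $e_n$ is primitive in the lattice of $Q(g)$, and $e_ng_\infty\in e_nK_\infty$. In particular $Fe_n$ has degree $N$. Suppose now that $\Phi_a^{(n)}(g)\ne0$ and $\Phi_f^{(n)}(\gamma g)\ne0$, with $\gamma\in\GL_n(F)$. By assumption $e_n\gamma=ce_n$ for some $c\in F^\times$. Primitivity gives $c\in\Fq^\times$, and the condition at infinity gives $c=1$. Thus $\mathcal P_f=\Phi_f^{(n)}$ on the support of $\Phi_a^{(n)}$. Unfolding $\mathcal P_a$, we get
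$$\langle\mathcal P_f,\mathcal P_a\rangle=\langle\Phi_f^{(n)},\Phi_a^{(n)}\rangle=\|W_1\|^2\langle f,a\rangle_G.$$
By \eqref{flag}, this applies to $f=a=1$, so $\|\mathcal P_1\|=\|W_1\|$.

Both $\mathcal P_f$ and $\mathcal P_a$ are supported on the same fibre of $\deg\det$. Their inner product is therefore unchanged if we periodize them under the central subgroup $T^{\mathbb Z}\subset F_\infty^\times$. By Lemma \ref{cusp}, the periodization of $\mathcal P_1$ decomposes along $\cF$. Its $\pi$-component has squared norm $w(\pi)\|\mathcal P_1\|^2$, and $f$ acts on it by $f(\pi)$. Hence $\langle\mathcal P_f,\mathcal P_a\rangle=\|W_1\|^2\langle f,a\rangle_\cF$.
\end{proof}

\begin{corollary}\label{short}
If $f$ and $a$ have lengths less than $n$ and the same weight $k<N-r$, then $\langle f,a\rangle_\cF=\langle f,a\rangle_G$.
\end{corollary}
\begin{proof}
For $1\le i<n$, the degree \eqref{flag} is at most $ir+k/i$. This function of $i$ is convex, and less than $N$ at $i=1$ and $i=n-1$. So Lemma \ref{criterion} applies.
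\end{proof}

\section{Proof of Theorem \ref{ortho}}\label{sec-ortho}

For large weights, a line of degree at least $N$ other than $Fe_n$ can appear. We show that it would create an unstable subspace of bounded dimension, on which $a$ acts through automorphic forms of small rank and small level. The forms $\tau_m$ are designed so that these contributions vanish.

Put $L=\lceil1/\eps\rceil$ and $i_0=2L$. We shall fix a small $\eta>0$ depending on $\eps$, and then take
\begin{equation}\label{param}
J=L+\lceil L/\eta\rceil,\qquad n_0>J^2/\eta .
\end{equation}
Increasing $n_0$, we have $J^2r\le\eta N$ and $r+3\le\eta N$. Implied constants in this section may depend on $\eps$ and $q$.

\subsection{The linear forms}
A unitary cuspidal representation $\sigma$ of $\GL_i(\A)$ will be called \emph{small} if $i\le i_0$ and $\sigma$ has a vector fixed by a principal congruence subgroup $K_i(\mathfrak n)$, for some effective divisor $\mathfrak n$ on $\mathbb P^1$ of degree at most $2\eta N$. The characters $u^{\deg}$ are called \emph{trivial}.

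A cusp form of level $\mathfrak n$ vanishes on a bundle $\bigoplus\mathcal O(d_k)$, with $d_k$ ordered, if two consecutive $d_k$ differ by more than $\deg\mathfrak n$. Each bundle has at most $q^{i^2\deg\mathfrak n}$ level structures. Hence, for large $N$, there are at most $q^{C_1\eta N}$ small representations up to trivial twists, where $C_1$ depends only on $i_0$. We fix $\eta$ so that
$$C_1\eta\le\eps/8,\qquad \eta\le\eps/(8i_0^2).$$

\begin{lemma}\label{forms}
There are forms $\tau_m=\sum_{\deg P=m}\nu_m(P)x_P$, for $\eps N\le m\le N/\eps$, which satisfy part (1) of Theorem \ref{ortho}, vanish on every nontrivial small $\sigma$, and take the value $(q^{1/2}u)^m$ on the character with $\lambda(P)=u^{\deg P}$.
\end{lemma}
\begin{proof}
Let $\sigma_0=1,\sigma_1,\dots$ represent the small representations up to trivial twists. They are unramified at primes of degree $m$. By the Ramanujan bound and the Riemann hypothesis for pairs \cite[Th\'eor\`eme VI.10]{L02}, together with the conductor bound of \cite{BH97},
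$$\sum_{\deg P=m}\overline{\lambda_{\sigma_x}(P)}\lambda_{\sigma_y}(P)=\frac{q^m}{m}\Big(\delta_{xy}\,\kappa_x+O(Nq^{-m/2})\Big).$$
Here $\kappa_x=\sum u^m$, summed over the group of $u$ with $\sigma_x\otimes u^{\deg}\simeq\sigma_x$, is a nonnegative integer. If $\kappa_x=0$, then $\lambda_{\sigma_x}$ vanishes on all primes of degree $m$, and we discard $x$.

In the remaining matrix, the error terms of each row and column add up to $O(q^{-\eps N/4})$. So we can solve $\sum_P\nu_m(P)\lambda_{\sigma_y}(P)=q^{m/2}\delta_{y0}$ with
$$\nu_m=mq^{-m/2}\Big(1+\sum_xc_x\overline{\lambda_{\sigma_x}}\Big),\qquad\sum_x|c_x|=O(q^{-\eps N/4}).$$
This gives the values on small representations, and $\sum_P|\nu_m(P)|^2=m(1+o(1))$. For $\pi\in\cF$, which has rank $n>i_0$, the same results give $\sum_{\deg P=m}\overline{\lambda_{\sigma_x}(P)}\lambda_\pi(P)=O(nq^{m/2})$. We conclude by \eqref{explicit}.
\end{proof}

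Fix $m_1,\dots,m_l$ as in the theorem. For $I\subset\{1,\dots,l\}$, let $a_I$ be the polynomial \eqref{defa} formed with the $m_i$, $i\in I$. It has weight $m(I)$. For commuting variables, assigning each cycle to one of two summands gives
\begin{equation}\label{coprod}
a_I(\tau'+\tau'')=\sum_{I'\subset I}a_{I'}(\tau')\,a_{I\setminus I'}(\tau'').
\end{equation}
Moreover $a_I$ vanishes at $\tau_m=y^m$ if $|I|\ge2$, since the signs of the permutations add up to zero.

\begin{lemma}\label{vanish}
Let $i\le i_0$, $\deg\mathfrak n\le2\eta N$ and $|I|>i$. Then $a_I$ annihilates every function on $\GL_i(F)\backslash\GL_i(\A)/K_i(\mathfrak n)$.
\end{lemma}
\begin{proof}
We use induction on $i$. Hecke operators are finite sums, so it is enough to treat a finitely supported function $\varphi$. On the constant term along a parabolic subgroup of type $(i',i'')$, the operator $\tau_m$ acts as $y_1^m\tau_m'+y_2^m\tau_m''$. Here $y_1,y_2>0$ are constants, and $\tau'_m,\tau''_m$ act on the two factors, on functions of level $\mathfrak n$. In each term of \eqref{coprod}, either $|I'|>i'$ or $|I\setminus I'|>i''$. By induction and homogeneity, $a_I\varphi$ is therefore cuspidal. But $a_I$ acts by zero on every small cuspidal representation, by Lemma \ref{forms} and the remark after \eqref{coprod}. Hence $a_I\varphi=0$.
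\end{proof}

\subsection{The support of the partial Poincar\'e series}
Put $D=(1-\eps/2)N$ and
$$E_j=\max\big(LN-(j-L)\eta N,\ \eps N/4\big).$$

\begin{proposition}\label{support}
If $L\le j\le J$, $g\in\GL_j(\A)$ and $\Phi_a^{(j)}(g)\ne0$, then $\ex(Q(g);D)<E_j$.
\end{proposition}

\begin{proof}
Write $Q=Q(g)$. By \eqref{flag}, the slopes of $Q$ are nonnegative, and $\deg Q\le L(1-\eps)N+J^2r<LN$. This proves the case $j=L$. It also shows that at most $i_0$ slopes exceed $D$.

Let $j>L$, and suppose that $\Phi_a^{(j)}(g)\ne0$ and $\ex(Q;D)\ge E_j$. The vector $s=e_j$ is primitive, and $Fs$ has degree $jr$. Put $\bar Q=Q/Fs$. By \eqref{rec} and induction,
\begin{equation}\label{stable}
\ex(\bar Q;D)<E_{j-1}\le\ex(Q;D)+\eta N.
\end{equation}
We shall deduce that $\Phi_a^{(j)}(g)=0$, which is a contradiction.

\smallskip
\emph{Step 1: a gap between slopes.} Let $d_i$ and $\bar d_i$ be the slopes of $Q$ and $\bar Q$, and let $V$ be spanned by the basis vectors $b_i$ with $d_i>D$. If $s\in V$, then \eqref{excess} applied to $V/Fs$ gives $\ex(\bar Q;D)\ge\ex(Q;D)+D-jr$, contrary to \eqref{stable}. So $V$ injects in $\bar Q$, and $\bar d_i\ge d_i$ whenever $d_i>D$. Comparing term by term, we get
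\begin{equation}\label{stable2}
\ex(\bar Q;D')-\ex(Q;D')<\eta N\qquad\text{for all }D'\ge D.
\end{equation}

Since $\ex(Q;D)\ge\eps N/4$, we have $d_1\ge D+\eps N/(4i_0)$. Hence there is $i\le i_0$ such that, with $D'=\max(d_{i+1},D)$,
$$d_i\ge D'+\eps N/(4i_0^2)\ge D'+2\eta N.$$
Let $V_1$ be spanned by $b_1,\dots,b_i$, and let $V_3=Q/(V_1+Fs)$. At each place, put
$$c_v=\log_q\big(\|s\|_v\big/\|s\bmod V_1\|_v\big)\ge0 .$$
By additivity, the image of $V_1$ in $\bar Q$ has degree $\deg V_1+\sum_vc_v$. Apply \eqref{excess} to this image, and to its extension by a line of $V_3$ of maximal degree. With \eqref{stable2}, we find that
\begin{equation}\label{smallc}
\sum_vc_v<\eta N,\qquad\text{and all slopes of }V_3\text{ are less than }D'+\eta N.
\end{equation}

\smallskip
\emph{Step 2: passing to a constant term.} Let $H=1+\operatorname{Hom}(V_3,V_1)$, a unipotent subgroup of $M_j$. On $\GL_j(\A)$, the function $\Phi_a^{(j)}$ is left invariant under $H(F)$. It is right invariant under
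$$K'=\prod_P\GL_j(\mathcal O_P)\times\{1+x:\|x\|_\infty<q^{-r-1}\}.$$
By \eqref{smallc}, the lattice of $\operatorname{Hom}(V_3,V_1)$ has a basis of vectors of norm at most $q^{-\eta N}\le q^{-r-1}$. Since $\A=F+\big(\prod_P\mathcal O_P\times T^{-1}\mathcal O_\infty\big)$, it follows that $H(\A)=H(F)\,(H(\A)\cap gK'g^{-1})$. Hence $\Phi^{(j)}_a(g)$ is the value at $g$ of its average over $H(F)\backslash H(\A)$.

By \eqref{shintani}, the restriction of $\Phi^{(j)}_a$ to $\GL_j(\A)$ is a constant multiple of $a\Phi_1^{(j)}$, where $a$ now acts by the Hecke operators of $\GL_j$. It therefore suffices to show that $(a\Psi)(g)=0$, where
$$\Psi(g')=\int_{H(F)\backslash H(\A)}\Phi_1^{(j)}(hg')\,dh .$$
The function $\Psi$ vanishes unless $s$ belongs to the lattice of $Q(g')$. By \eqref{flag}, all slopes are at most $jr$ on the support of $\Phi_1^{(j)}$. Since $H(\A)$ does not change the degree of $V_1$,
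\begin{equation}\label{psisupp}
\Psi(g')=0\quad\text{if $V_1$ has degree greater than $ijr$ in }Q(g').
\end{equation}

\smallskip
\emph{Step 3: the level.} Choose a complement $V_2$ of $V_1$ over $F$ which contains $s$. At each place there is a projection onto $V_1$ which kills $s$ and has norm at most $q^{c_v}$. To obtain it, take an orthogonal projection, write $s=s_1+s_2$ accordingly, and subtract $s_1$ times a linear form which vanishes on $V_1$, equals $1$ at $s_2$, and has norm $1/\|s_2\|_v$. Any two projections onto $V_1$ killing $s$ are conjugate under $H(F_v)$. Replacing $g$ by an element of $H(\A)g$, we may thus assume that the projection along $V_2$ has norm at most $q^{c_v}$ at every place.

Let $S$ consist of infinity and the primes with $c_P>0$. For $P\notin S$ the lattice splits as $\Lambda_{1,P}\oplus\Lambda_{2,P}$, with $s$ primitive in $\Lambda_{2,P}$. Let $g_2\in\GL(V_2)(\A)$ have trivial components in $S$, and consider
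\begin{equation}\label{slice}
g_1\longmapsto\Psi(g_1g_2g),\qquad g_1\in\GL(V_1)(\A).
\end{equation}
This function is left invariant under $\GL(V_1)(F)\subset M_j(F)$. It is right invariant under the stabilizer of $\Lambda_{1,P}$ for $P\notin S$, under the elements with $\|g_1-1\|_P\le q^{-c_P}$ for primes $P\in S$, and under those with $\|g_1-1\|_\infty<q^{-r-1-c_\infty}$. So, after a right translation, it has level $\mathfrak n$ with
$$\deg\mathfrak n\le\sum_vc_v+r+3\le2\eta N.$$
In particular, no prime occurring in the $\tau_m$ lies in $S$.

\smallskip
\emph{Step 4: the Hecke action.} Let $P\notin S$. Consider a lattice $\Lambda_1\oplus\Lambda_2$ at $P$ with $\Lambda_2\subset\Lambda_{2,P}$. Then $s$ is either primitive in $\Lambda_2$ or does not belong to it. In the second case, $\Psi$ and all its images under Hecke operators vanish at this lattice and at its sublattices.

In the first case, the sublattices of colength one are of two kinds. Some are of the form $\Lambda_1\oplus\Lambda_2'$. The others meet $V_1$ in a sublattice $\Lambda_1'$ of colength one, and are graphs of maps $\Lambda_2\to\Lambda_1/\Lambda_1'$. For each $\Lambda'_1$, exactly $|P|^{j-i-1}$ of these graphs contain $s$. They are all translates of $\Lambda_1'\oplus\Lambda_2$ under $H(F_P)$, because $\Lambda_2/\mathcal O_Ps$ is free.

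It follows that, on these split lattices, $\tau_m$ acts as $y^m\tau'_m+\tau''_m$. Here $y>0$ is a constant, $\tau'_m$ is the operator $\tau_m$ of $\GL(V_1)$, and $\tau''_m$ changes only $\Lambda_2$. By \eqref{coprod},
$$(a\Psi)(g)=\sum_{I\subset\{1,\dots,l\}}y^{m(I)}\big(a_I(\tau')\,a_{I^c}(\tau'')\Psi\big)(g).$$
The terms with $|I|>i$ vanish, by Lemma \ref{vanish} applied to \eqref{slice}. A term with $|I|\le i$ involves only values of $\Psi$ at points where $V_1$ has degree
$$d_1+\dots+d_i-m(I)\ \ge\ iD-i(1-\eps)N\ =\ i\eps N/2\ >\ ijr .$$
It vanishes by \eqref{psisupp}. Hence $(a\Psi)(g)=0$.
\end{proof}

We can now prove part (2) of the theorem. Suppose that $\Phi_a^{(n)}(g)\ne0$. By \eqref{rec}, after multiplying $g$ by an element of $M_n(F)$, we have $g\in U^J(\A)g'K$ with $g'\in\GL_J(\A)$ and $\Phi_a^{(J)}(g')\ne0$. The quotient of $Q(g)$ by $\langle e_{J+1},\dots,e_n\rangle$ is $Q(g')$. By Proposition \ref{support}, its slopes are less than $D+\eps N/4<N$. The remaining quotients of the standard flag have degrees $ir$ for $J<i\le n$. So $Fe_n$ is the only line of degree at least $N$, and Lemma \ref{criterion} applies. This completes the proof of Theorem \ref{ortho}.

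\section{Proof of Theorem \ref{charac}}\label{sec-charac}

We first check \eqref{BS} for the sine process. If $\tau_m$ is the $m$-th power sum of a set of variables, then \eqref{defa} is a multiple of the monomial symmetric function with parts $m_1,\dots,m_l$. When all $m_i\le N$, it is therefore a combination of Schur functions with at most $N$ columns. The substitution $\tau_m=-\operatorname{tr}(u^m)$, with $u\in U(N)$, turns these into Schur functions of $u$ with at most $N$ rows, up to sign. These are orthonormal for the Haar measure, and the other Schur functions of $u$ vanish. So part (2) of Theorem \ref{ortho} holds for a Haar unitary matrix, the Gaussian model being independent variables $\tau_m$ of variance $m$ \cite[Chapter I]{Mac95}. The passage to the limit in Lemma \ref{limit} then gives \eqref{BS}.

It remains to prove that at most one law satisfies the assumptions and \eqref{BS}. Let $X$ be such a process.

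\subsection{Exponential observables}
Let $\Delta(x)$ be the signed number of points between $0$ and $x$, minus $x$. By the Borel--Cantelli lemma and monotonicity, $\Delta(x)=O(|x|^{2/3})$ almost surely. Hence
$$X(\eta)=\lim_{A\to\infty}\Big(\sum_{x\in X,\ |x|\le A}\eta(x)-\int_{-A}^A\eta\Big)$$
exists if $\eta=O(x^{-2})$. It also exists if $\eta\to0$ at infinity and $\eta'=O(x^{-2})$, in which case it equals $-\int\eta'\Delta$. This extends our notation, since functions in $\mathcal S$ have integral zero. If $|\eta'|\le C\delta^2/(1+\delta^2x^2)$ and $\eta\to0$ at infinity, the variance bound gives
\begin{equation}\label{low}
\|X(\eta)\|_{L^2}=O\big(\delta\sqrt{\log(1/\delta)}\big)\qquad(\delta\to0).
\end{equation}
This covers the functions obtained by cutting off $\hat\eta$ smoothly to frequencies of size $\delta$, when $\hat\eta$ is smooth on each side of $0$.

The function $\Xi(z)=e^{-i\pi z}\lim_A\prod_{x\in X,|x|\le A}(1-z/x)$ is entire. For $z_i,w_i$ in the open lower half-plane $\C_-$,
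\begin{equation}\label{ratio}
\prod_{i=1}^l\frac{\Xi(z_i)}{\Xi(w_i)}=e^{-X(\log R)},\qquad R(x)=\prod_{i=1}^l\frac{x-w_i}{x-z_i}.
\end{equation}

Let $\mathcal G$ be the set of functions $g=1+\gamma$, with $\gamma(x)=\int_0^1\hat\gamma(\xi)e^{2\pi i\xi x}d\xi$, such that $\hat\gamma$ is smooth on $[0,1]$ and vanishes near $1$, and $g$ has no zero in the closed upper half-plane.

\begin{lemma}\label{expo}
For $g\in\mathcal G$ and every polynomial $f$ as in \eqref{BS},
$$\E\big|e^{-X(\log g)}\big|^2=e^{\|\log g\|^2},\qquad \E\big[\overline{f(X)}e^{-X(\log g)}\big]=\E\big[\overline{f(Z)}e^{-Z(\log g)}\big].$$
\end{lemma}
\begin{proof}
Each $H_l(\gamma;X)$ is itself an admissible polynomial. So, by \eqref{BS}, the map $H_l(\gamma;Z)\mapsto H_l(\gamma;X)$ extends to an isometry $\iota$ of the closed linear span in $L^2$, and $\E[\overline{f(X)}\iota(Y)]=\E[\overline{f(Z)}Y]$. It suffices to show that $e^{-Z(\log g)}$ lies in this span and has image $e^{-X(\log g)}$. We use that $\|\eta\|$ is dominated by the Sobolev norm $H^1(\R)$, and that $\eta\mapsto e^{Z(\eta)}$ is holomorphic with values in $L^2$.

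If $\gamma\in\mathcal S_{(0,1)}$ and $\|\hat\gamma\|_1<1$, the series $\sum_l(-1)^lH_l$ converges to the required exponential, in $L^2$ for $Z$ and almost surely for $X$.

Next, suppose only that $\|\hat\gamma\|_1<1$. Cut off $\hat\gamma$ near $0$ to get $\gamma_\delta\in\mathcal S_{(0,1)}$. Then $\log(1+\gamma_\delta)\to\log g$ in $H^1(\R)$. Also $X(\gamma_\delta)\to X(\gamma)$ by \eqref{low}, and $\log(1+\gamma_\delta)-\gamma_\delta\to\log g-\gamma$ in $L^1(\R)$. So $X(\log(1+\gamma_\delta))\to X(\log g)$ in probability, and the claim follows.

In general, the translates $g(\cdot+s)$ belong to $\mathcal G$ for $s$ in a half-plane $\Im s>-\delta_0$, and they fall under the previous case when $\Im s$ is large. Both exponentials are holomorphic in $s$, the first in $L^2$ and the second almost surely. We conclude by analytic continuation.
\end{proof}

We now approximate $R$ by elements of $\mathcal G$. Let $0<b<1$, and let $\chi$ be smooth on $[0,\infty)$, equal to $1$ on $[0,b]$, and supported in $[0,1)$. For $\Im v>0$, put
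$$B(v)=-2\pi i\int_0^\infty(1-\chi(\xi))e^{2\pi i\xi v}d\xi=O\big(|v|^{-2}e^{-2\pi b\Im v}\big),$$
the bound following from two integrations by parts. Write
$$R(x)=1+\sum_i\frac{c_i}{x-z_i},\qquad c_i=\frac{\prod_j(z_i-w_j)}{\prod_{j\ne i}(z_i-z_j)},\qquad\rho(x)=\sum_ic_iB(x-z_i).$$
The Fourier transform of $R-\rho-1$ is $\chi$ times that of $R-1$. Moreover $\rho(x)$ is the divided difference of $\zeta\mapsto B(x-\zeta)\prod_j(\zeta-w_j)$ at the points $z_i$. It is thus holomorphic in $z$, even where the $z_i$ coincide. For fixed $w$, and all $\Im z_i\le-Y\le-2$, we get
\begin{equation}\label{tail}
\Big|\frac{\rho(x)}{R(x)}\Big|\le\frac{C(1+|z|)^Ce^{-2\pi bY}}{1+|x|^2}
\end{equation}
on a half-plane $\Im x\ge-\delta_0$, with $\delta_0>0$. When the numerator is less than $1/2$, we have $R-\rho\in\mathcal G$. If also $\chi$ is supported in $[0,1/p)$, then $(R-\rho)^p\in\mathcal G$.

\begin{lemma}\label{moments}
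The variable $\sum_{x\in X}(1+x^2)^{-1}$ has exponential moments of all orders. For fixed $w\in\C_-$ and $p\ge1$,
$$\Big\|\frac{\Xi(z)}{\Xi(w)}\Big\|_{L^p}\le C(1+|z|)^Ce^{2\pi(\Im z)_+}\quad(z\in\C),\qquad
\Big\|\frac{\Xi(iY)}{\Xi(w)}\Big\|_{L^{3/2}}\le CY^{1/2}e^{2\pi Y}\quad(Y\ge1).$$
\end{lemma}
\begin{proof}
We may take $p$ to be an integer, and $\chi$ supported in $[0,1/p)$. Let $l=1$ and $g=R-\rho$. For $w=-i$ and $z=-iY$ with $Y\ge2$, we have $-\log|R(x)|\ge\frac38(1+x^2)^{-1}$. By \eqref{tail}, $-\log|g(x)|\ge\frac14(1+x^2)^{-1}$ for $Y$ large. The first assertion follows from Lemma \ref{expo} applied to $g^p$.

For general $w$, suppose that $-\Im z\ge C'\log(2+|z|)$, with $C'$ large. By \eqref{tail} and the first assertion, $e^{X(\log(g/R))}$ is bounded in every $L^p$. By Cauchy's estimate, $\|\log(g/R)\|=O(1/|z|)$. Hence
$$\|\log g\|^2=\|\log R\|^2+O(1)=\log\frac{|z-\bar w|^2}{4\,\Im z\,\Im w}+O(1).$$
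Lemma \ref{expo} applied to $g^p$, and H\"older's inequality, give a polynomial bound for $\Xi(z)/\Xi(w)$ in $L^p$. Applied to $g$, they give the bound $CY^{1/2}$ in $L^{3/2}$ at $z=-iY$. Finally, $|e^{i\pi z}\Xi(z)|$ is an even function of $\Im z$ which increases with $|\Im z|$. This extends the bounds as stated.
\end{proof}

\subsection{Uniqueness}
Consider two laws satisfying the assumptions, and let $\E^*$ be the difference of their expectations. Fix a polynomial $f$. We prove by induction on $l$ that
\begin{equation}\label{goal}
\E^*\Big[\overline{f(X)}\prod_{i=1}^l\frac{\Xi(z_i)}{\Xi(w_i)}\Big]=0
\end{equation}
for all $z\in\C^l$ and distinct $w_i\in\C_-$. The case $l=0$ is contained in \eqref{BS}.

Let $\mathcal D(z)$ be the left side of \eqref{goal}, multiplied by the Cauchy determinant $\det(1/(z_i-w_j))$. By the induction hypothesis, $\mathcal D$ is entire. By Lemma \ref{moments} and the Paley--Wiener--Schwartz theorem, $\mathcal D(z)=\int e^{2\pi i\xi\cdot z}\hat{\mathcal D}(d\xi)$ for a distribution $\hat{\mathcal D}$ supported in $[-1,0]^l$.

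We claim that $\hat{\mathcal D}$ is supported in the union of the faces $\{\xi_i=-1\}$. Fix $0<b'<b<1$, a large constant $A_0$, and a small $\delta>0$. For large $Y$, consider the region
$$\Omega_Y=\big\{z:\ |\Re z_i|\le e^{\delta Y},\ -A_0Y\le\Im z_i\le-Y\text{ for all }i\big\}.$$
If $\delta$ is small enough, the numerator in \eqref{tail} tends to zero uniformly on $\Omega_Y$. The function $\E^*[\overline{f(X)}e^{-X(\log(R-s\rho))}]$ vanishes at $s=1$, by Lemma \ref{expo}. At $s=0$ it is the left side of \eqref{goal}, by \eqref{ratio}. Integrating its derivative, we find that this left side equals
$$-\sum_ic_i\int_0^1\E^*\Big[\overline{f(X)}\,X\Big(\frac{B(\cdot-z_i)}{R-s\rho}\Big)\,e^{-X(\log(R-s\rho))}\Big]ds .$$
The Vandermonde factor of the Cauchy determinant cancels the poles of $c_i$. By Lemma \ref{moments} and the bound on $B$, we obtain on $\Omega_Y$
$$\mathcal D(z)=\sum_ie^{-2\pi ibz_i}G_i(z),\qquad G_i\text{ holomorphic},\quad|G_i(z)|\le C(1+|z|)^C.$$

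Let $\phi_i(z)=\int\hat\phi_i(\xi)e^{2\pi i\xi z}d\xi$, with $\hat\phi_i\in C_c^\infty((-1,b'))$. On $\C_-$ we have
$$|\phi_i(z)|\le C_Ae^{2\pi b'|\Im z|}(1+|z|)^{-A}\qquad\text{for every }A.$$
In $\int_{\R^l}\mathcal D\prod_i\phi_i(z_i)\,dz$, move all contours to $\Im z_i=-Y$. The part outside $\Omega_Y$ tends to zero as $Y\to\infty$, on taking $A$ large. Inside $\Omega_Y$, in the term containing $G_i$, move the $i$-th contour further to $\Im z_i=-A_0Y$. The vertical sides are negligible, again for $A$ large. What remains is
$$O\Big(\exp\big(-2\pi(b-b')A_0Y+2\pi lY\big)\Big),$$
which tends to zero if $A_0$ is large enough. So the integral is zero. As $b'$ is arbitrarily close to $1$, the claim follows.

A compactly supported distribution has finite order. Hence $\prod_i(\partial_{z_i}+2\pi i)^k\mathcal D=0$ for some $k$. Put
$$\mathcal D_1=\prod_{i\ge2}(\partial_{z_i}+2\pi i)^k\mathcal D.$$
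Then $e^{2\pi iz_1}\mathcal D_1$ is a polynomial in $z_1$. At $z_1=iY$, the Cauchy determinant is $O(1/Y)$. The last bound of Lemma \ref{moments} thus gives $e^{2\pi iz_1}\mathcal D=O(Y^{-1/2})$, locally uniformly in the other variables. By Cauchy's estimate, the same holds for $\mathcal D_1$. So $\mathcal D_1=0$. Repeating the argument with $z_2,\dots,z_l$, we get $\mathcal D=0$, which is \eqref{goal}.

Differentiate \eqref{goal} in each $z_i$ at $z=w$. This gives $\E^*[\overline{f(X)}\prod_iX(1/(\cdot-w_i))]=0$. By Cauchy's formula on the line $\Im w=-1$, the two laws therefore give the same joint moments to the variables $X(\eta)$ and $\overline{X(\eta)}$, for $\eta\in\mathcal S$. These variables have exponential moments by Lemma \ref{moments}, so their joint laws agree. By \eqref{low}, the same is true for all $X(\phi)$ with $\hat\phi\in C_c^\infty(\R)$. Such functions are dense in the Schwartz space, so the two laws are equal. This completes the proof of Theorem \ref{charac}.

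\section{Proofs of Theorem \ref{main} and Corollary \ref{coro}}\label{sec-main}

Write $X_N=X_{\pi,\omega}$. This process is stationary, of intensity one. If $x_1,\dots,x_N$ are its points in a period, then
$$\sum_je^{2\pi imx_j/N}=e^{-2\pi im\omega}p_m(\pi).$$
From now on, we include the factor $e^{-2\pi im\omega}$ in $p_m$, and in every polynomial of weight $m$. Averaging over $\omega$ makes different weights orthogonal, as they are in the Gaussian model.

We shall use the following observation. Consider a sum $N^{-1}\sum_{m\le CN}c_mp_m$ with bounded coefficients, and change each $p_m(\pi)$ by $O(n)$. The sum changes by $O(n)$ uniformly, and by $O(nN^{-1/2})$ in $L^2(d\omega)$. Since $n=N^{o(1)}$, the change tends to zero in every $L^p$.

\begin{lemma}\label{counts}
Every moment of the number of points of $X_N$ in $(0,1]$ is bounded along the sequence. For $0\le x\le N$, the number of points in $(0,x]$ has variance
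$$O\big(\log(2+x)+n^2(1+x)/N\big).$$
\end{lemma}
\begin{proof}
Fix an integer $p\geq 1$. Use Selberg's majorant and minorant of degree at most $N/(2p)$ \cite[Chapter 1]{M94}. The number of points in $(0,x]$ then lies between two expressions of the form
$$x+O(p)+2\Re\sum_{1\le m\le N/(2p)}c_mp_m,\qquad |c_m|=O_p\Big(\min\Big(\frac{1+x}N,\frac1m\Big)\Big).$$
Replace $p_m$ by the main term of \eqref{explicit}, whose Gaussian variance is at most $m$. By Corollary \ref{short}, the $2p$-th absolute moment of the resulting sum is at most
$$p!\,\Big(\sum_m m|c_m|^2\Big)^p=O_p\big(\log^p(2+x)\big).$$
For $x=1$, the error of the replacement is negligible by the observation above. For $p=1$ and any $x$, its mean square is $O(n^2\sum_m|c_m|^2)=O(n^2(1+x)/N)$.
\end{proof}

\begin{lemma}\label{limit}
Every limit point $X$ of $X_N$ satisfies the assumptions of Theorem \ref{charac} and the relations \eqref{BS}.
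\end{lemma}
\begin{proof}
By Lemma \ref{counts}, $X$ is stationary of intensity one and has the required moment bounds. Joint moments of Schwartz linear statistics also converge along the subsequence.

Fix $f$, $l$ and $\gamma$. Choose $\eps\le1/\max(l,3)$ such that $\hat\gamma$ is supported in $[\eps,1-\eps]$, and the transforms of the test functions in $f$ are supported in $[\eps,1/\eps]$. By Poisson summation,
$$X_N(\eta)=N^{-1}\sum_m\hat\eta(m/N)\,p_m.$$
The $b$-th power of the $N$-periodization of $\gamma$ differs from the periodization of $\gamma^b$ by $O(N^{-2})$. Therefore
$$X_N(\gamma^b)=N^{-b}\sum_{m_1,\dots,m_b}\hat\gamma(m_1/N)\cdots\hat\gamma(m_b/N)\,p_{m_1+\dots+m_b}+O(1/N).$$
Replace $p_m$ by $-\tau_m$ in these sums. By the observation above, the errors tend to zero in every $L^p$. Since
$$l!\,H_l(\gamma;X)=\sum_{\sigma\in S_l}\ \prod_{C\text{ cycle of }\sigma}X(\gamma^{|C|}),$$
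the variable $H_l(\gamma;X_N)$ becomes
$$\frac{(-1)^l}{l!\,N^l}\sum_{m_1,\dots,m_l}\hat\gamma(m_1/N)\cdots\hat\gamma(m_l/N)\,a_{m_1,\dots,m_l},$$
where $a_{m_1,\dots,m_l}$ is the polynomial \eqref{defa}. By Theorem \ref{ortho}, its correlation with the modified $f$ is exactly that of the Gaussian model, once $n$ is large. In that model the $\tau_m$ are independent, of variance $m(1+o(1))$. The covariances of our linear forms are then Riemann sums, which converge to the covariances of $Z$. This proves \eqref{BS}.
\end{proof}

The processes $X_N$ have intensity one, so they are tight. By Lemma \ref{limit} and Theorem \ref{charac}, they converge in law to the sine process.

We have
$$\xi_{\pi,\omega}(z)=\prod_{j=1}^N\frac{1-e^{2\pi i(x_j+z)/N}}{1-e^{2\pi ix_j/N}}.$$
This is the rescaled characteristic polynomial of the rotation invariant configuration $(e^{-2\pi ix_j/N})_j$. Proposition 6.1 of \cite{NN22} states that such functions converge in law to $e^{i\pi z}\lim_A\prod_{x\in X,|x|\le A}(1-z/x)$ under two conditions. The rescaled zeros must converge to a simple process $X$ of intensity one, and the variance of their number in an interval of length $x$ must be $O(1+x^{2\alpha})$ for some $\alpha<1$. The sine process is invariant under reflection, and Lemma \ref{counts} gives $\alpha=1/2$. Repeated zeros, if any, can first be separated by an arbitrarily small perturbation. This proves part (1) of Theorem \ref{main}.

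For part (2), let $\nu_\pi$ be the law of $\xi_{\pi,\omega}$ given $\pi$. Its mean converges to the law of $\xi_\infty$. So the random measures $\nu_\pi$ are tight, and any limit point $\nu$ has this mean. Almost surely, $\nu$ is carried by functions which are given in terms of their zeros by the product defining $\xi_\infty$. By Hurwitz's theorem, the law of the zeros under $\nu$ is stationary. The sine process is ergodic \cite{So00}, hence extremal among stationary laws. So the zeros form a sine process under almost every $\nu$, and $\nu$ is the law of $\xi_\infty$. This proves part (2).

If part (1) of Corollary \ref{coro} failed, there would be pairs $(n,N)$ with $n\to\infty$ and $N\ge e^n$ contradicting part (2) of the theorem. Part (2) of the corollary follows from convergence in law and the moment bounds of Lemma \ref{counts}. Part (3) follows by choosing $\pi_k$ with $d(\pi_k)\to0$.

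\begin{thebibliography}{BDPW}

\bibitem[Ba16]{Ba16} J.-D. Bauch, Lattices over polynomial rings and applications to function fields, preprint (2016).

\bibitem[BDPW]{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions, arXiv:2302.07664.

\bibitem[Bl23]{Bl23} V. Blomer, Density theorems for $\GL(n)$, Invent. Math. 232 (2023).

\bibitem[BOS06]{BOS06} A. Borodin, G. Olshanski and E. Strahov, Giambelli compatible point processes, Adv. in Appl. Math. 37 (2006).

\bibitem[BoHu]{BH26} P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

\bibitem[Bu87]{B87} C. J. Bushnell, Hereditary orders, Gauss sums and supercuspidal representations of $\GL_N$, J. Reine Angew. Math. 375/376 (1987).

\bibitem[BH97]{BH97} C. J. Bushnell and G. Henniart, An upper bound on conductors for pairs, J. Number Theory 65 (1997).

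\bibitem[CLLR]{CLLR14} V. Chandee, Y. Lee, S.-C. Liu and M. Radziwi{\l}{\l}, Simple zeros of primitive Dirichlet $L$-functions and the asymptotic large sieve, Q. J. Math. 65 (2014).

\bibitem[CNN17]{CNN17} R. Chhaibi, J. Najnudel and A. Nikeghbali, The circular unitary ensemble and the Riemann zeta function: the microscopic landscape and a new approach to ratios, Invent. Math. 207 (2017).

\bibitem[FGKV]{FGKV98} E. Frenkel, D. Gaitsgory, D. Kazhdan and K. Vilonen, Geometric realization of Whittaker functions and the Langlands conjecture, J. Amer. Math. Soc. 11 (1998).

\bibitem[FGV02]{FGV02} E. Frenkel, D. Gaitsgory and K. Vilonen, On the geometric Langlands conjecture, J. Amer. Math. Soc. 15 (2002).

\bibitem[J22]{J22} S. Jana, The second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions, Forum Math. Sigma 10 (2022).

\bibitem[K13]{K13} N. M. Katz, Witt vectors and a question of Keating and Rudnick, Int. Math. Res. Not. (2013).

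\bibitem[KS99]{KS99} N. M. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc., 1999.

\bibitem[Laf02]{L02} L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. 147 (2002).

\bibitem[LR20]{LR20} J. C. Lagarias and B. Rodgers, Higher correlations and the alternative hypothesis, Q. J. Math. 71 (2020).

\bibitem[Lau87]{La87} G. Laumon, Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions, Duke Math. J. 54 (1987).

\bibitem[Le85]{Le85} A. K. Lenstra, Factoring multivariate polynomials over finite fields, J. Comput. System Sci. 30 (1985).

\bibitem[Mac95]{Mac95} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.

\bibitem[MPPR]{MPPR} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, Uniform twisted homological stability, arXiv:2402.00354.

\bibitem[Mo73]{M73} H. L. Montgomery, The pair correlation of zeros of the zeta function, Proc. Sympos. Pure Math. 24 (1973).

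\bibitem[Mo94]{M94} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, Amer. Math. Soc., 1994.

\bibitem[NN22]{NN22} J. Najnudel and A. Nikeghbali, Convergence of random holomorphic functions with real zeros and extensions of the stochastic zeta function, arXiv:2202.04284.

\bibitem[NN26]{NN26} J. Najnudel and A. Nikeghbali, Cauchy laws for zeta logarithmic derivatives and stationary Stieltjes transforms, arXiv:2609.15862.

\bibitem[R10]{R10} Z. Rudnick, Traces of high powers of the Frobenius class in the hyperelliptic ensemble, Acta Arith. 143 (2010).

\bibitem[RS96]{RS96} Z. Rudnick and P. Sarnak, Zeros of principal $L$-functions and random matrix theory, Duke Math. J. 81 (1996).

\bibitem[Sh76]{Sh76} T. Shintani, On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $P$-adic fields, Proc. Japan Acad. 52 (1976).

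\bibitem[Sod18]{S18} S. Sodin, On the critical points of random matrix characteristic polynomials and of the Riemann $\xi$-function, Q. J. Math. 69 (2018).

\bibitem[Sos00]{So00} A. Soshnikov, Determinantal random point fields, Russian Math. Surveys 55 (2000).

\bibitem[W24]{W24} V. Y. Wang, Notes on zeta ratio stabilization, arXiv:2402.01214.

\end{thebibliography}
\end{document}
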